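\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{chngcntr}
\usepackage[colorlinks=true]{hyperref}

\counterwithout{subsection}{section}
\counterwithin{equation}{subsection}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introquestion}[introtheorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\PP}{\mathbf P}
\newcommand{\Aff}{\mathbf A}
\newcommand{\FF}{\mathbf F}
\newcommand{\CC}{\mathbf C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
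\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Hypersurfaces and products of curves]{Hypersurfaces over finite fields and domination by products of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that over every field, finite fields included, there are smooth hypersurfaces in projective space which are not dominated by a product of curves. This rests on a rigidity theorem for rational maps to Zariski general hypersurfaces of large degree, valid in all characteristics.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we settle Grothendieck's question on domination by products of curves for hypersurfaces over finite fields, where neither of the two classical obstructions applies.

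\begin{introtheorem}\label{A}
Let $N\ge 3$.
\begin{enumerate}
\item[(a)] Over an algebraically closed field of any characteristic, a general hypersurface of degree $d\ge 768N^4$ in $\PP^N$ is not dominated by a product of curves.
\item[(b)] Over any field $k$, in particular over any finite field, and for all sufficiently large $d$, there is a smooth hypersurface of degree $d$ in $\PP^N_k$ which is not dominated by a product of curves over $\bar k$.
\end{enumerate}
\end{introtheorem}

A variety $X$ is \emph{dominated by a product of curves}, or DPC, if there is a dominant rational map $C_1\times\dots\times C_r\dashrightarrow X$ with all $C_i$ curves. The map is allowed to be inseparable. The word \emph{general} refers to a dense Zariski open set. This is essential, since the complement of countably many proper closed subsets need not have any point over $\overline{\FF}_p$.

Part (a) is a special case of our main result, which concerns arbitrary ambient varieties and maps that need not be dominant.

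\begin{introtheorem}\label{B}
Let $V$ be a smooth projective variety of dimension $N\ge2$ over an algebraically closed field, let $L$ be a very ample line bundle on $V$, and let $d\ge 768N^4$. A general $X\in|L^d|$ has the following properties.
\begin{enumerate}
\item[(a)] For all varieties $S$ and $T$, every rational map $S\times T\dashrightarrow X$ factors through one of the two projections.
\item[(b)] For every variety $W$, only finitely many rational maps $W\dashrightarrow X$ have nonzero differential.
\end{enumerate}
\end{introtheorem}

\subsection*{Context and previous work}
Grothendieck asked whether every variety is DPC; see Serre's letter of March 31, 1964 in \cite{CS} and the notes to it. Unirational varieties, abelian varieties and Fermat hypersurfaces are DPC \cite{SK,Schoen}. The property is especially useful over finite fields, because a DPC surface satisfies the Tate conjecture \cite{Tate}. The known counterexamples come from two sources.

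(i) A rational map from a product to an abelian variety is a sum of maps defined on the factors. Hence a DPC subvariety of an abelian variety is a sum of curves. This is the basis of Serre's counterexample, and of Schreieder's theorem that an irreducible complex theta divisor is DPC only when it is the theta divisor of a Jacobian \cite{Schreieder}. Such arguments can be made over $\overline{\FF}_p$, but they say nothing about simply connected varieties.

(ii) The cohomology of a DPC variety is constrained by that of curves. Deligne \cite[\S7]{Deligne} and Schoen \cite{Schoen} turned this into an obstruction, which shows for instance that a very general complex surface of degree at least $4$ in $\PP^3$ is not DPC. It requires a large Mumford--Tate or Galois group. Over a finite field the Galois group is procyclic, and the Tate conjecture even predicts that all motives come from abelian varieties \cite[Remark 2.7]{Milne}.

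This leaves the following case of Grothendieck's question, which to our knowledge was open already for surfaces in $\PP^3$.

\begin{introquestion}\label{C}
Is every smooth hypersurface in projective space over $\overline{\FF}_p$ dominated by a product of curves?
\end{introquestion}

Theorem \ref{A} gives a negative answer for all $p$ and in all dimensions at least two. Over $\CC$, it replaces ``very general'' by ``general'' in (ii) when the degree is large. This is not a formal matter, and it is false for quartic surfaces: those of Picard number $20$ are dense, and each of them is dominated by a product of elliptic curves \cite{Shioda}. We have not tried to optimize the degree bound, and our method gives no information on K3 or elliptic surfaces over $\overline{\FF}_p$.

Our tools come from the study of hyperbolicity. Maps to a variety with ample cotangent bundle are known to be rigid \cite{NS,MD}. Combined with Xie's theorem \cite{Xie}, which holds in all characteristics (see also \cite{BD}), this already leads to simply connected varieties over $\overline{\FF}_p$ which are not DPC, namely complete intersections of large codimension. However, the cotangent bundle of a smooth hypersurface in $\PP^N$, $N\ge3$, is never ample, so higher jets are needed. For general complex hypersurfaces of large degree, positivity of higher jets was proved by Brotbek \cite{Brotbek} and made effective by Deng \cite{Deng}, and B\'erczi and Kirwan \cite{BK} proved hyperbolicity in $\PP^N_\CC$ in degrees of order $N^4$. Cadorel \cite{Cadorel} explains how jet differentials bound the degrees of separable maps from curves over an arbitrary field.

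\subsection*{Ingredients and outline of the proof of Theorem \ref{B}}
We work with a projective variety $V_m$ which parametrizes jets of smooth curves in $V$, viewed as subschemes of length $m$, together with their limits. This model was studied by B\'erczi \cite{Berczi}. It carries a line bundle $\lambda$ with fibre $\det H^0(\cO_Z)$ at $Z$. We call $X$ \emph{$m$-positive} if $\lambda$ is ample on the locus where $Z\subseteq X$. There are three steps.

(1) In Theorem \ref{rigid} we show that $m$-positivity implies both assertions of Theorem \ref{B}. Given a map $C\times D\dashrightarrow X$, we restrict it to the product of $D$ with a fixed thickened point of $C$. This produces a curve on which $\lambda$ has nonpositive degree. The argument is related to the known fact that negatively twisted jet differentials on a product of curves vanish along the factors; see \cite{DR}.

(2) In Proposition \ref{estimate} we construct one $m$-positive hypersurface. As in \cite{MN,Brotbek}, its equation is a combination of high powers of monomials. We take $m$ larger than the number of terms. Along any curve in $V_m$, the terms then satisfy few linear relations, and an elementary lemma shows that the sheaf of relations is very negative. Consequently the terms generate a very positive subsheaf of the tautological bundle. The computation is the same in all characteristics.

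(3) Following Brotbek's strategy, we pass from this example to a general hypersurface by the openness of ampleness. This gives Theorem \ref{general}.

\subsection*{Proof of Theorem \ref{A}}
Apply Theorem \ref{B}(a) with $V=\PP^N$. By induction on the number of factors, a rational map from a product of curves to $X$ factors through one of the curves. It is not dominant, since $\dim X\ge2$. This proves (a).

If $k$ is infinite, every dense open subset of the space of hypersurfaces over $\bar k$ has a $k$-point, so (b) follows from (a). If $k$ is finite, Theorem \ref{finite} provides smooth $m$-positive hypersurfaces over $k$ in all large degrees, by carrying out step (2) with Poonen's sieve \cite{Poonen}. They are not DPC by Theorem \ref{rigid}(a). \qed

\subsection*{Conventions}
The ground field $k$ is algebraically closed, of arbitrary characteristic; in Section \ref{sec:finite} it is $\overline{\FF}_q$. Varieties are integral, and points are closed. The degree of a coherent sheaf on a smooth projective curve is the degree of its determinant, so that a torsion sheaf has degree equal to its length.

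\section{Preliminaries}

From now on, $V$ is a smooth projective variety of dimension $N\ge2$, the line bundle $L$ is very ample on $V$, and $m\ge2$ is an integer.

\subsection{The curvilinear Hilbert scheme}
The closed immersions of $\Spec k[\varepsilon]/(\varepsilon^m)$ into $V$ form an irreducible variety of dimension $Nm$, which is open in a jet scheme of $V$. Sending an immersion to its support and its image defines a morphism to $V\times\Hilb^m(V)$. We denote the closure of its image by $V_m$. The nonempty fibres of this morphism have dimension $m-1$, since they are the orbits under change of parameter. Therefore
\begin{equation}\label{dimVm}
\dim V_m=(N-1)m+1.
\end{equation}

Every point of $V_m$ is a pair $(x,Z)$, where $Z$ is a subscheme of length $m$ supported at $x$. In particular $\cO_Z$ is a quotient of $\cO_{V,x}/\fm_x^m$. As $L$ is very ample, it follows that
\begin{equation}\label{surj}
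H^0(V,L^e)\longrightarrow H^0(Z,L^e|_Z)\quad\text{is surjective for } e\ge m-1.
\end{equation}

Let $\lambda$ be the determinant of the tautological vector bundle on $V_m$, whose fibre at $(x,Z)$ is $H^0(\cO_Z)$. Let $H$ be the pullback of $L$ under $(x,Z)\mapsto x$. The reduced fibre of $V_m$ over $x$ maps injectively to the Grassmannian of $m$-dimensional quotients of $\cO_{V,x}/\fm_x^m$, and $\lambda$ is the pullback of the Pl\"ucker bundle. Thus $\lambda$ is relatively ample over $V$, and $\lambda\otimes H^b$ is ample for $b\gg0$.

\subsection{The positivity condition}
For a closed subscheme $X\subseteq V$, let $X_m\subseteq V_m$ be the closed subset of pairs $(x,Z)$ with $Z\subseteq X$.

\begin{definition}
The subscheme $X$ is \emph{$m$-positive} if $\lambda|_{X_m}$ is ample.
\end{definition}

For smooth $X$ and $m=2$, this means that $\Omega_X$ is ample. The condition is inherited by closed subschemes, and it is preserved by algebraically closed extensions of $k$.

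\begin{lemma}\label{open}
The $m$-positive members of $|L^d|$ form a Zariski open subset.
\end{lemma}

\begin{proof}
The condition $Z\subseteq X$ defines a closed subset of $V_m\times|L^d|$, whose fibre over $X$ has support $X_m$. Ampleness on the fibres of a proper morphism is an open condition on the base \cite[9.6.4]{EGA}, and it does not depend on nilpotents.
\end{proof}

\subsection{Families over a curve}\label{families}
Let $D$ be a smooth projective curve and $\gamma\colon D\to V_m$ a morphism. It consists of a morphism $x\colon D\to V$ and a subscheme $\cZ\subset D\times V$, flat of degree $m$ over $D$ and supported on the graph of $x$. We write $\pi\colon\cZ\to D$ and $z\colon\cZ\to V$ for the projections, and we put
\[
\cL=x^*L,\qquad h=\deg\cL=\deg\gamma^*H .
\]
Note that $\gamma^*\lambda=\det\pi_*\cO_\cZ$.

\begin{lemma}\label{basic}
With this notation the following hold.
\begin{enumerate}
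\item For any $d$, the vector bundle $\cE=(\pi_*z^*L^d)\otimes\cL^{2m-d}$ has degree $\deg\gamma^*\lambda+2m^2h$, and every subsheaf of $\cE$ has degree at most $\deg\cE$.
\item Let $t\in D$, $u\in\cO_{V,x(t)}$ and $n\ge0$. Then $z^*u^{m+n}$ is divisible by $x^*u^n$ in $(\pi_*\cO_\cZ)_t$, and it is zero if $x^*u=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cN\subset\cO_\cZ$ be the ideal of the graph of $x$. The generic fibre of $\pi$ is local of length $m$ and $\pi$ is flat, so $\cN^m=0$.

(1) The powers of $\cN$ induce a filtration of $\cE$ with graded pieces
\[
(\cN^j/\cN^{j+1})\otimes\cL^{2m},\qquad 0\le j<m .
\]
Their ranks add up to $m$, which gives the formula for the degree. The conormal bundle of the graph in $D\times V$ is $x^*\Omega_V$, so $\cN^j/\cN^{j+1}$ is a quotient of $\operatorname{Sym}^j x^*\Omega_V$. Since $\Omega_V\otimes L^2$ is globally generated, so is each graded piece. Every quotient of $\cE$ is therefore an iterated extension of globally generated sheaves, and has nonnegative degree.

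(2) Write $z^*u=x^*u+\xi$ with $\xi\in\cN$, and expand $(x^*u+\xi)^{m+n}$ using $\xi^m=0$.
\end{proof}

\section{Ruling out maps from products}

\subsection{}
Here we reduce Theorem \ref{B} to a positivity statement.

\begin{theorem}\label{rigid}
Let $X\subseteq V$ be a closed subscheme which is $m$-positive for some $m\ge2$.
\begin{enumerate}
\item[(a)] Every rational map $S\times T\dashrightarrow X$ from a product of two varieties factors through one of the projections.
\item[(b)] For every variety $W$, only finitely many rational maps $W\dashrightarrow X$ have nonzero differential.
\end{enumerate}
\end{theorem}

Both parts use the following comparison.

\begin{lemma}\label{compare}
Let $D$ be a smooth projective curve. Let $\pi\colon\cW\to D$ be a finite flat morphism with a section $s$, whose fibres are isomorphic to $\Spec k[\varepsilon]/(\varepsilon^m)$. Let $\varphi\colon\cW\to X$ be a morphism which is a closed immersion on at least one fibre. Then $\varphi\circ s$ lifts to a morphism $\gamma\colon D\to X_m$ with
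\[
\deg\gamma^*\lambda\le\deg\pi_*\cO_\cW .
\]
\end{lemma}

\begin{proof}
The finite morphism $(\pi,\varphi)\colon\cW\to D\times X$ is a closed immersion over a dense open subset of $D$. Let $\cZ$ be its scheme-theoretic image. The direct image of $\cO_\cZ$ on $D$ is a subsheaf of $\pi_*\cO_\cW$ of full rank. In particular $\cZ$ is flat of degree $m$ over $D$. The pair $(\varphi\circ s,\cZ)$ defines a morphism $\gamma\colon D\to V\times\Hilb^m(V)$. It sends a dense open subset of $D$ into $X_m$, hence all of $D$. Taking determinants of the above inclusion gives the inequality.
\end{proof}

\subsection{Proof of Theorem \ref{rigid}(a)}
Suppose that $f\colon S\times T\dashrightarrow X$ factors through neither projection. We may take $S$ and $T$ affine. For general $s,s'\in S$ and $t,t'\in T$, the point $f(s,t)$ differs from both $f(s',t)$ and $f(s,t')$. Choose irreducible curves through $s,s'$ and through $t,t'$, and let $C$ and $D$ be their smooth projective models. We obtain a rational map
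\[
f\colon C\times D\dashrightarrow X
\]
which again factors through neither projection.

Next we arrange that the derivative of $f$ along $C$ is not identically zero. Put $K=k(D)$ and regard $f$ as a nonconstant morphism $C_K\to V_K$. If its differential vanishes, then $k$ has characteristic $p>0$, and the coordinates of $f$ lie in
\[
\ker\big(d\colon K(C)\to\Omega_{K(C)/K}\big)=K\cdot K(C)^p=K(C^{(p)}).
\]
Thus $f=f'\circ(F_C\times\mathrm{id}_D)$, where $F_C\colon C\to C^{(p)}$ is the relative Frobenius. The map $f'$ also factors through neither projection. Replacing $f$ by $f'$ divides the positive integer $\deg(f^*L|_{C_K})$ by $p$, so this process stops.

The indeterminacy locus of $f$ is finite. Hence for general $c\in C$ the map $f$ is defined along $c\times D$, it is nonconstant on this curve, and its derivative along $C$ is nonzero at some point of this curve. Let $mc\subset C$ be the subscheme of length $m$ supported at $c$. Lemma \ref{compare} applies to $\cW=mc\times D$ and $\varphi=f|_\cW$. As $\pi_*\cO_\cW$ is a trivial bundle, we get a nonconstant morphism $\gamma\colon D\to X_m$ with $\deg\gamma^*\lambda\le0$. This contradicts the ampleness of $\lambda|_{X_m}$. \qed

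\subsection{Proof of Theorem \ref{rigid}(b)}
Assume first that $W=C$ is a smooth projective curve of genus $g$. Fix $b>0$ such that $\lambda^b\otimes H^{-1}$ is ample on $X_m$. Given $f\colon C\to X$ with $df\ne0$, apply Lemma \ref{compare} to the thickened diagonal $\cW=m\Delta\subset C\times C$, with $\pi=\mathrm{pr}_1$ and $\varphi=f\circ\mathrm{pr}_2$. The bundle $\pi_*\cO_\cW$ is filtered with graded pieces $\omega_C^j$ for $0\le j<m$. Therefore
\[
\deg f^*L<b\deg\gamma^*\lambda\le b\,m(m-1)(g-1).
\]
It follows that the open subscheme of $\Hom(C,X)$ where $df\neq0$ is of finite type. If it were infinite, it would contain an irreducible curve $T$, and the evaluation map $C\times T\to X$ would contradict (a).

In general, suppose that $f_1,f_2,\ldots$ are distinct rational maps $W\dashrightarrow X$ with nonzero differential. We may assume that $W$ is smooth and, after extending the ground field, that $k$ is uncountable. There is then a tangent vector $\xi$ at a point $w\in W$ such that all $f_i$ are defined at $w$, the points $f_i(w)$ are distinct, and $df_i(\xi)\ne0$ for all $i$. Restrict the $f_i$ to a curve which is smooth at $w$ and tangent to $\xi$. On its smooth projective model we obtain a contradiction to the first case. \qed

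\section{Constructing positive hypersurfaces}

\subsection{}
In view of Theorem \ref{rigid}, the next result implies Theorem \ref{B}.

\begin{theorem}\label{general}
If $m=8N^2$ and $d\ge12m^2=768N^4$, then a general member of $|L^d|$ is $m$-positive.
\end{theorem}

We set up the construction with a little more freedom than is needed here, so that it can be used again in Section \ref{sec:finite}.

\subsection{The equation}\label{equation}
Put
\[
m=8N^2,\qquad\delta=4N-4,\qquad I=\{0,\dots,N\}\times\{1,\dots,\delta\},\qquad M=|I|.
\]
Note that $M=4N^2-4<m/2$. Fix $\ell\ge1$ and sections
\[
u_1,\dots,u_N,\ y_1,\dots,y_\delta\in H^0(V,L^\ell)
\]
such that no $N+1$ of them have a common zero. Let $R\ge1$. For $1\le j\le N$ and $1\le\nu\le\delta$ define
\begin{align*}
v_{j\nu}&=u_j^{(\delta-\nu)R}\,y_\nu^{\nu R},& w_{j\nu}&=(u_jy_\nu)^m\,v_{j\nu},\\
v_{0\nu}&=y_\nu^{\delta R},& w_{0\nu}&=y_\nu^{2m}\,v_{0\nu}.
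\end{align*}
The sections $w_{0\nu}$ are included so that the $w_i$, $i\in I$, have no common zero. Given $e\ge0$ and $a=(a_i)\in H^0(V,L^e)^I$, we consider
\[
F_a=\sum_{i\in I}a_iw_i\in H^0(V,L^d),\qquad d=e+\ell(2m+\delta R).
\]

For $x\in V$, let $I(x)$ be the set of $i\in I$ with $w_i(x)\ne0$.

\begin{definition}
A point $x\in V$ is \emph{bad for $a$} if there is a pair $(x,Z)\in V_m$ such that the linear relations among the elements
\[
a_iw_i|_Z\in H^0(Z,L^d|_Z),\qquad i\in I(x),
\]
form a vector space of dimension at least $2N-2$.
\end{definition}

We record a count of conditions. For $n\le M$, the set of $m\times n$ matrices with kernel of dimension at least $2N-2$ is either empty, or closed of codimension
\begin{equation}\label{codim}
(2N-2)(m-n+2N-2)\ge(N-1)m+4 .
\end{equation}

\begin{lemma}\label{nobad}
If $e\ge m-1$ and $a$ is general, then no point is bad for $a$.
\end{lemma}

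\begin{proof}
Fix $(x,Z)\in V_m$. The sections $w_i$ with $i\in I(x)$ are invertible on $Z$. By \eqref{surj}, the linear map $a\mapsto(a_iw_i|_Z)_{i\in I(x)}$ is therefore onto a space of $m\times|I(x)|$ matrices. By \eqref{codim} and \eqref{dimVm}, the tuples $a$ for which there are $2N-2$ independent relations on $Z$ have codimension greater than $\dim V_m$. The corresponding constructible subset of $V_m\times H^0(V,L^e)^I$ thus does not dominate the second factor.
\end{proof}

\subsection{Subsheaves of a trivial bundle}
The exponents above are chosen with the following lemma in mind.

\begin{lemma}\label{chain}
Let $\cM$ be a line bundle on a smooth projective curve $D$, with sections $u\ne0$ and $y_1,\dots,y_\delta$. Assume that at each zero of $u$ at most $n$ of the $y_\nu$ vanish. Let $\cK\subseteq\cO_D^{\delta}$ be a subsheaf of rank at most $s$ such that
\[
\big(u^{(\delta-\nu)R}y_\nu^{\nu R}\big)_{1\le\nu\le\delta}\in H^0(D,\cK\otimes\cM^{\delta R}).
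\]
Then $\deg\cK\le-(\delta-s-n)R\deg\cM$.
\end{lemma}

\begin{proof}
Let $\cK_\nu\subseteq\cO_D^\nu$ be the saturation of the projection of $\cK$ to the first $\nu$ coordinates, with $\cK_0=0$. Forgetting the last coordinate gives a map $p_\nu\colon\cK_\nu\to\cK_{\nu-1}$. Its cokernel is torsion and its kernel is a subsheaf of $\cO_D$, so $\deg\cK_\nu\le\deg\cK_{\nu-1}-\length(\coker p_\nu)$. Summing over $\nu$ gives
\begin{equation}\label{sumcoker}
\deg\cK\le\deg\cK_\delta\le-\sum_{\nu=1}^\delta\length(\coker p_\nu).
\end{equation}
Since $\rk\cK_\delta\le s$, all but at most $s$ of the maps $p_\nu$ are injective.

Let $t$ be a zero of $u$, of order $\mu$, and trivialize $\cM$ near $t$. The vector
\[
v^{(\nu)}=\big(u^{(\nu-1)R}y_1^R,\ u^{(\nu-2)R}y_2^{2R},\ \dots,\ y_\nu^{\nu R}\big)
\]
belongs to the stalk $\cK_{\nu,t}$, because $u^{(\delta-\nu)R}v^{(\nu)}$ does and $\cK_\nu$ is saturated. Moreover
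\[
p_\nu(v^{(\nu)})=u^R\,v^{(\nu-1)}.
\]
For at least $\delta-s-n$ values of $\nu$, the map $p_\nu$ is injective and $y_\nu(t)\ne0$. For each of them, $\cK_{\nu,t}$ and $\cK_{\nu-1,t}$ are free modules of the same rank. The last entry of $v^{(\nu)}$ is a unit, so $v^{(\nu)}$ is part of a basis of $\cK_{\nu,t}$. Hence $u^R$ divides $\det p_\nu$, and $\coker p_\nu$ has length at least $R\mu$ at $t$.

The point $t$ thus contributes at least $(\delta-s-n)R\mu$ to the sum in \eqref{sumcoker}. The orders $\mu$ add up to $\deg\cM$, and the lemma follows.
\end{proof}

\subsection{The main estimate}
We return to the notation of \S\ref{equation}.

\begin{proposition}\label{estimate}
Put $c=d-2m-\ell\delta R\ge0$. Assume that only finitely many points of $V$ are bad for $a$, and that
\begin{equation}\label{numerical}
N\ell R>Mc+2m^2 .
\end{equation}
Then the zero scheme $X$ of $F_a$ is $m$-positive.
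\end{proposition}

\begin{proof}
It is enough to show that $\lambda\otimes H^{-1}$ is nef on $X_m$. Indeed,
\[
\lambda^{b+1}=(\lambda\otimes H^{-1})^b\otimes(\lambda\otimes H^b),
\]
and the last factor is ample for $b\gg0$. So let $\gamma\colon D\to X_m$ be a morphism from a smooth projective curve. In the notation of \S\ref{families}, we must prove $\deg\gamma^*\lambda\ge h$. If $x$ is constant, this follows from the relative ampleness of $\lambda$. We therefore assume $h>0$.

\emph{Step 1: the sheaf of relations.}
Let $S$ be the set of $i\in I$ with $x^*w_i\neq0$. We apply Lemma \ref{basic}(2), in local trivializations, to the powers of $u_j$ and $y_\nu$ which make up $w_i$. If $i\notin S$, we find $z^*w_i=0$. If $i\in S$, we find that the section $z^*(a_iw_i)$ of $\pi_*z^*L^d$ is divisible by the nonzero section $x^*v_i$ of $\cL^{\ell\delta R}$. In other words, there is a homomorphism
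\[
\sigma_i\colon\cL^{\ell\delta R}\longrightarrow\pi_*z^*L^d
\quad\text{with}\quad\sigma_i(x^*v_i)=z^*(a_iw_i).
\]
After twisting by $\cL^{2m-d}$, these maps combine into
\[
\sigma\colon\cO_D^S\otimes\cL^{-c}\longrightarrow\cE,
\]
with $\cE$ as in Lemma \ref{basic}(1). Write $\ker\sigma=\cK\otimes\cL^{-c}$, where $\cK\subseteq\cO_D^S$.

For general $t\in D$, the point $x(t)$ is not bad and $I(x(t))=S$. On the fibre at $t$, the map $\sigma$ sends the $i$-th basis vector to a nonzero multiple of $a_iw_i|_{\cZ_t}$. Hence
\begin{equation}\label{rankK}
\rk\cK\le2N-3 .
\end{equation}
Every fibre of $\cZ$ lies in $X$, so the section $z^*F_a$ of the vector bundle $\pi_*z^*L^d$ is zero. This says that
\begin{equation}\label{vinK}
(x^*v_i)_{i\in S}\in H^0(D,\cK\otimes\cL^{\ell\delta R}).
\end{equation}

\emph{Step 2: its degree.}
The common zero locus of $u_1,\dots,u_N$ misses the ample divisor $y_1=0$, so it is finite. We can thus fix $j\ge1$ with $x^*u_j\ne0$. Let $\cK'\subseteq\cO_D^\delta$ be the projection of $\cK$ to the coordinates $(j,1),\dots,(j,\delta)$, where the coordinates outside $S$ are set to zero. The kernel of $\cK\to\cK'$ is a subsheaf of a trivial bundle, so $\deg\cK\le\deg\cK'$.

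If $(j,\nu)\notin S$, then $x^*y_\nu=0$ and hence $x^*v_{j\nu}=0$. By \eqref{vinK}, the vector $(x^*v_{j\nu})_{1\le\nu\le\delta}$ is therefore a section of $\cK'\otimes\cL^{\ell\delta R}$. At a zero of $u_j$, at most $N-1$ of the $y_\nu$ vanish. Lemma \ref{chain} with $\cM=\cL^\ell$, together with \eqref{rankK}, now gives
\[
-\deg\cK\ge\big(\delta-(2N-3)-(N-1)\big)R\ell h=N\ell Rh .
\]

\emph{Step 3: conclusion.}
The image of $\sigma$ is isomorphic to $(\cO_D^S/\cK)\otimes\cL^{-c}$. It has rank at most $M$, and hence degree at least $(N\ell R-Mc)h$. By Lemma \ref{basic}(1),
\[
\deg\gamma^*\lambda+2m^2h=\deg\cE\ge(N\ell R-Mc)h .
\]
Since both sides of \eqref{numerical} are integers, we obtain $\deg\gamma^*\lambda\ge h$.
\end{proof}

\subsection{Proof of Theorem \ref{general}}
Take $\ell=1$, and let the $u_j$ and $y_\nu$ be general sections of $L$. Write
\[
d-2m=e+\delta R\qquad\text{with}\qquad m\le e<m+\delta .
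\]
Then $c=e<\frac54m$, so $Mc+2m^2<\frac{21}{8}m^2$. On the other hand,
\[
NR>\tfrac14\delta R>\tfrac14(d-4m)\ge3m^2-m>\tfrac{21}{8}m^2 .
\]
Thus \eqref{numerical} holds. For general $a$ we have $F_a\ne0$, and there are no bad points by Lemma \ref{nobad}. Proposition \ref{estimate} gives an $m$-positive member of $|L^d|$, and Lemma \ref{open} shows that the general member is $m$-positive. This proves Theorem \ref{general}, and with it Theorem \ref{B}. \qed

\begin{remark}
The exceptions to Theorem \ref{B} lie in a closed subset of $|L^d|$ of codimension greater than $r$, as soon as $d\ge768(N+r)^4$. To see this, apply Theorem \ref{general} to $V\times\PP^r$ and $L\boxtimes\cO(1)$, so that $m=8(N+r)^2$. A general divisor in the resulting linear system defines a finite morphism $\PP^r\to|L^d|$, and all its fibres over $\PP^r$ are $m$-positive. The complement of the open set in Lemma \ref{open} is therefore disjoint from a closed subvariety of dimension $r$.
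\end{remark}

\begin{remark}
Let $B$ be a smooth projective curve and take $V=\PP^n\times B$ in Theorem \ref{B}. By part (b), the generic fibre of $X\to B$ is a hypersurface in $\PP^n_{k(B)}$ with only finitely many points over each finite separable extension of $k(B)$.
\end{remark}

\section{Finding examples over a given finite field}\label{sec:finite}

\subsection{}
A dense open set need not have points over a prescribed finite field, so Theorem \ref{general} does not suffice for Theorem \ref{A}(b). The missing statement is the following.

\begin{theorem}\label{finite}
Let $\FF_q$ be a finite field, $N\ge2$ and $m=8N^2$. For all sufficiently large $d$, there is a smooth hypersurface of degree $d$ in $\PP^N_{\FF_q}$ which is $m$-positive over $\overline{\FF}_q$.
\end{theorem}

We choose the coefficients of $F_a$ at random and follow the method of \cite{Poonen}, including its device of decoupling derivatives by means of Frobenius powers. In this section $k=\overline{\FF}_q$, $V=\PP^N$ and $L=\cO(1)$. The \emph{degree} of a point $x$ is $[\FF_q(x):\FF_q]$.

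\subsection{Avoiding points of large degree}
Let $A$ be a finite-dimensional quotient algebra of $\FF_q[t_1,\dots,t_N]$, and let $A_n$ be the image of the polynomials of degree at most $n$. The subspaces $A_n$ increase strictly until they reach $A$, so
\begin{equation}\label{span}
\dim A_n\ge\min(n+1,\dim A).
\end{equation}

\begin{lemma}\label{sieve}
Let $U\subseteq\Aff^N_k$ be open. Let $B\subseteq U\times\Aff^r_k$ have dimension less than $r$, and be defined by $b$ polynomials of degree at most $\Delta$. Let $1\le n\le\Delta$, and choose $g_1,\dots,g_r\in\FF_q[t_1,\dots,t_N]$ of degree at most $n$, uniformly and independently. Then the probability that $(x,g_1(x),\dots,g_r(x))\in B$ for some $x\in U$ of degree greater than $n$ is at most $r\Delta^{b+r}q^{-n}$.
\end{lemma}

\begin{proof}
Let $B_i$ be the set of $(x,\theta)\in B$ with $\theta_j=g_j(x)$ for all $j\le i$. By B\'ezout's inequality, it has at most $\Delta^{b+r}$ irreducible components. Call a component \emph{large} if it contains a point $(x,\theta)$ with $x$ of degree greater than $n$.

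Given $g_1,\dots,g_{i-1}$, pick one such point on each large component of $B_{i-1}$. By \eqref{span} for $A=\FF_q(x)$, each of these points satisfies $\theta_i=g_i(x)$ with probability at most $q^{-n}$. Outside an event of probability at most $r\Delta^{b+r}q^{-n}$, this happens at no step. Then every large component of $B_i$ is properly contained in a large component of $B_{i-1}$, and so has dimension less than $r-i$. In particular $B_r$ has no large component.
\end{proof}

\subsection{Proof of Theorem \ref{finite}}
\subsubsection{Choice of parameters}
By homogeneous prime avoidance, we can successively choose $N+\delta$ forms of positive degree over $\FF_q$, none of which vanishes on a component of the zero locus of any set of earlier ones. No $N+1$ of them have a common zero. Suitable powers of these forms have a common degree $\ell$, and we take them as the $u_j$ and $y_\nu$ of \S\ref{equation}.

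Put $\eta=1/(8M)$, and for large $d$ let
\[
R=\Big\lfloor\frac{(1-\eta)d}{\ell\delta}\Big\rfloor,\qquad e=d-\ell(2m+\delta R).
\]
Here and below, implied constants are independent of $d$. Both $e$ and $c$ are equal to $\eta d+O(1)$. The left side of \eqref{numerical} is at least $(1-\eta)d/4+O(1)$, and its right side is $d/8+O(1)$. So \eqref{numerical} holds for large $d$.

Fix a power $Q\ge m$ of the characteristic and put $n=\lfloor(e-m)/Q\rfloor$, which grows linearly with $d$. Let the $a_i$ be independent uniformly random forms of degree $e$ over $\FF_q$. We call a point $x$ \emph{singular} if $F_a$ vanishes to order at least two at $x$.

\subsubsection{Points of degree greater than $n$}
We claim that with probability tending to one, no such point is bad or singular. It suffices to work on one standard affine chart, with coordinates $t_1,\dots,t_N$. Write
\[
a_i=a_i^0+\sum_{|\beta|<m}t^\beta g_{i\beta}^Q ,
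\]
where the $a_i^0$ and $g_{i\beta}$ are independent uniformly random polynomials of degrees at most $e$ and $n$ respectively. This does not change the distribution of $a$. Fix the $a_i^0$, and let $r$ be the number of pairs $(i,\beta)$. For $\theta\in k^r$ put
\[
a_i^\theta=a_i^0+\sum_{|\beta|<m}\theta_{i\beta}^Q\,t^\beta .
\]
Since $Q\ge m$, we have $a_i\equiv a_i^\theta$ modulo $\fm_x^m$ when $\theta=(g_{i\beta}(x))$. The monomials $t^\beta$ with $|\beta|<m$ form a basis of $\cO_{V,x}/\fm_x^m$. By translation we identify this ring with $J=k[t]/(t)^m$.

Let $P$ be the fibre of $V_m$ over the origin. All fibres of $V_m\to\PP^N$ are isomorphic, so $\dim P=(N-1)(m-1)$ by \eqref{dimVm}. For $S\subseteq I$, let $\Sigma_S\subseteq J^S$ be the set of tuples whose images in $\cO_Z$ satisfy at least $2N-2$ independent relations for some $Z\in P$. This set is closed, because $P$ is projective, and it does not depend on $d$. By \eqref{codim}, it is empty or of codimension at least
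\[
(N-1)m+4-\dim P>N .
\]

Let $U_S$ be the open part of the chart on which $w_i\ne0$ for all $i\in S$, and put
\[
B_S=\big\{(x,\theta)\in U_S\times\Aff^r:\ (a_i^\theta w_i\bmod\fm_x^m)_{i\in S}\in\Sigma_S\big\}.
\]
For fixed $x\in U_S$, the map from $\theta$ to this tuple is the coordinatewise $Q$-th power followed by a surjective affine-linear map. The fibres of $B_S$ over $U_S$ therefore have codimension greater than $N$, and $\dim B_S<r$. Similarly, let $B'$ be the set of $(x,\theta)$ with $\sum_i a_i^\theta w_i\in\fm_x^2$. As the $w_i$ have no common zero, the fibres of $B'$ have codimension $N+1$, so $\dim B'<r$.

Each of these finitely many sets is defined by $O(1)$ equations of degree $O(d)$, uniformly in the $a_i^0$. If $x$ is bad or singular, then $(x,(g_{i\beta}(x)))$ lies in $B_{I(x)}$ or in $B'$. By Lemma \ref{sieve}, the probability that this occurs for some $x$ of degree greater than $n$ is at most $d^{O(1)}q^{-n}$. This proves the claim.

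\subsubsection{Points of degree at most $n$}
There are only finitely many of these, so it does not matter whether they are bad. We need to ensure that they are not singular. From here on, $x$ runs over the closed points of $\PP^N_{\FF_q}$.

If $\deg x\le n$, then $\cO_x/\fm_x^2$ has dimension $(N+1)\deg x\le e$ over $\FF_q$, and some $w_i$ is invertible at $x$. By \eqref{span}, the class of $F_a$ modulo $\fm_x^2$ is uniformly distributed. So $x$ is singular with probability
\[
\rho_x=q^{-(N+1)\deg x}.
\]
For a fixed finite set of points and large $d$, the forms of degree $e$ surject onto the union of their first infinitesimal neighbourhoods, and so these events are independent.

There are $O(q^{Nj})$ closed points of degree $j$. Hence $\sum_x\rho_x$ converges and $\rho=\prod_x(1-\rho_x)$ is positive. Choose $j_0$ with $\sum_{\deg x>j_0}\rho_x<\rho/2$. For large $d$, the probability that no point of degree at most $n$ is singular is at least
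\[
\prod_{\deg x\le j_0}(1-\rho_x)-\sum_{\deg x>j_0}\rho_x>\frac\rho2 .
\]

Combining this with the previous claim, we find for every large $d$ a tuple $a$ over $\FF_q$ with no singular points and only finitely many bad points. The hypersurface $F_a=0$ is smooth, and it is $m$-positive by Proposition \ref{estimate}. This proves Theorem \ref{finite} and completes the proof of Theorem \ref{A}. \qed

\begin{thebibliography}{EGA}

\bibitem[B\'er17]{Berczi}
G.~B\'erczi, \emph{Tautological integrals on curvilinear Hilbert schemes}, Geom. Topol. \textbf{21} (2017), 2897--2944.

\bibitem[BK24]{BK}
G.~B\'erczi and F.~Kirwan, \emph{Non-reductive geometric invariant theory and hyperbolicity}, Invent. Math. \textbf{235} (2024), 81--127.

\bibitem[Bro17]{Brotbek}
D.~Brotbek, \emph{On the hyperbolicity of general hypersurfaces}, Publ. Math. IH\'ES \textbf{126} (2017), 1--34.

\bibitem[BD18]{BD}
D.~Brotbek and L.~Darondeau, \emph{Complete intersection varieties with ample cotangent bundles}, Invent. Math. \textbf{212} (2018), 913--940.

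\bibitem[Cad26]{Cadorel}
B.~Cadorel, \emph{Generalized algebraic Morse inequalities and Hasse--Schmidt jet differentials}, preprint arXiv:2604.19207 (2026).

\bibitem[CS01]{CS}
P.~Colmez and J.-P.~Serre (eds.), \emph{Correspondance Grothendieck--Serre}, Documents Math\'ematiques 2, Soc. Math. France, Paris, 2001.

\bibitem[Del72]{Deligne}
P.~Deligne, \emph{La conjecture de Weil pour les surfaces K3}, Invent. Math. \textbf{15} (1972), 206--226.

\bibitem[Den20]{Deng}
Y.~Deng, \emph{On the Diverio--Trapani conjecture}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020), 787--814.

\bibitem[DR15]{DR}
S.~Diverio and E.~Rousseau, \emph{The exceptional set and the Green--Griffiths locus do not always coincide}, Enseign. Math. \textbf{61} (2015), 417--452.

\bibitem[EGA]{EGA}
A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES \textbf{28} (1966).

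\bibitem[MD84]{MD}
M.~Martin-Deschamps, \emph{Propri\'et\'es de descente des vari\'et\'es \`a fibr\'e cotangent ample}, Ann. Inst. Fourier \textbf{34} (1984), 39--64.

\bibitem[MN96]{MN}
K.~Masuda and J.~Noguchi, \emph{A construction of hyperbolic hypersurface of $\PP^n(\CC)$}, Math. Ann. \textbf{304} (1996), 339--362.

\bibitem[Mil94]{Milne}
J.~S.~Milne, \emph{Motives over finite fields}, in Motives, Proc. Sympos. Pure Math. 55, Part 1, Amer. Math. Soc., 1994, 401--459.

\bibitem[NS82]{NS}
J.~Noguchi and T.~Sunada, \emph{Finiteness of the family of rational and meromorphic mappings into algebraic varieties}, Amer. J. Math. \textbf{104} (1982), 887--900.

\bibitem[Poo04]{Poonen}
B.~Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. \textbf{160} (2004), 1099--1127.

\bibitem[Sch96]{Schoen}
C.~Schoen, \emph{Varieties dominated by product varieties}, Internat. J. Math. \textbf{7} (1996), 541--571.

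\bibitem[Sch16]{Schreieder}
S.~Schreieder, \emph{Theta divisors with curve summands and the Schottky problem}, Math. Ann. \textbf{365} (2016), 1017--1039.

\bibitem[Shi06]{Shioda}
T.~Shioda, \emph{Kummer sandwich theorem of certain elliptic K3 surfaces}, Proc. Japan Acad. Ser. A \textbf{82} (2006), 137--140.

\bibitem[SK79]{SK}
T.~Shioda and T.~Katsura, \emph{On Fermat varieties}, T\^ohoku Math. J. \textbf{31} (1979), 97--115.

\bibitem[Tat94]{Tate}
J.~Tate, \emph{Conjectures on algebraic cycles in $\ell$-adic cohomology}, in Motives, Proc. Sympos. Pure Math. 55, Part 1, Amer. Math. Soc., 1994, 71--83.

\bibitem[Xie18]{Xie}
S.-Y.~Xie, \emph{On the ampleness of the cotangent bundles of complete intersections}, Invent. Math. \textbf{212} (2018), 941--996.

\end{thebibliography}

\end{document}
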